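\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Weyl type bounds without annular decay]{Weyl type bounds without annular decay and their optimality on Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a doubling space of exponent $\nu>1$ with a mean value inequality, we prove that the harmonic functions of growth order at most $d$ form a space of dimension $O(d^{\nu-1})$. No information on the measure of annuli is needed, and $\nu$ can be lowered to any exponent above the conformal dimension. We then show that the exponent is optimal on every Carnot group, already for arbitrarily small conformal perturbations of a left-invariant metric. For example, on the three-dimensional Heisenberg group such perturbations raise the dimension from order $d^2$ to order $d^3$.
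\end{abstract}

\subjclass[2020]{58J05, 35B53, 31E05, 53C17}
\keywords{Harmonic functions of polynomial growth, doubling measure, annular decay, conformal dimension, Carnot group}

\maketitle

\tableofcontents

\section{Introduction}

This paper deals with a question left open by the solution, due to T.~Colding and W.~Minicozzi \cite{CM1}, of Yau's conjecture on harmonic functions of polynomial growth. They proved that on a complete manifold $M$ with the doubling property and a Poincar\'e inequality, the space $\cH_d(M)$ of harmonic functions growing at most like the $d$-th power of the distance is finite dimensional. The question is how fast its dimension can increase with $d$ under these hypotheses alone. If the volumes of balls satisfy
\begin{equation}\label{doubling}
V(x,R)\leq C_D\,(R/r)^{\nu}\,V(x,r),\qquad 0<r\leq R,
\end{equation}
the Euclidean case suggests the Weyl type bound $\dim\cH_d(M)\leq Cd^{\nu-1}$.

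This bound is known under nonnegative Ricci curvature with $\nu=\dim M$ \cite{CM2}, \cite{Li}, and P.~Li \cite{Li} obtained it from a mean value inequality whenever \eqref{doubling} holds with $C_D=1$. That restriction is a serious one. It forces an annulus of relative width $\varepsilon$ to have relative measure $O(\varepsilon)$, and this is the source of the gain of one power of $d$. For a general constant $C_D$, the known arguments give the exponent $\nu$, or $\nu-\beta$ if such annuli have relative measure $O(\varepsilon^\beta)$; see \cite{CM3}, \cite{LW}, and \cite{De} for graphs. On a geodesic space this annular decay holds for some $\beta>0$ \cite{CM3}, \cite{Bu}, \cite{Te}, but in general not for $\beta=1$. The later extensions of the Weyl type bound, to groups of polynomial growth by Hua and Jost \cite{HJ} and to $RCD$ spaces by Hua, Kell and Xia \cite{HKX}, also rest on a precise volume comparison. For finite dimensionality beyond doubling we refer to \cite{LQSZ}, and for the failure of the exact Euclidean count under nonnegative Ricci curvature to \cite{O}.

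We prove the Weyl type bound for every $C_D$ and every $\nu>1$ (Theorem \ref{upper} and Corollary \ref{cordoubling}). Only covering numbers enter the exponent, and the distance does not have to be geodesic. One may therefore change the distance quasisymmetrically, and this replaces $\nu$ by any exponent larger than the conformal dimension (Theorem \ref{conformal}).

This leads to a second question, which takes most of our effort: for a given geometry, is this the right exponent? Let $G$ be a Carnot group of dimension $n$ and homogeneous dimension $Q$. The bound is $d^{Q-1}$, as in \cite{HJ}. But for a left-invariant metric, harmonic functions of polynomial growth are polynomials \cite{Al}. They are determined by their Cauchy data on a hyperplane, so the dimension is $O(d^{n-1})$, and $n<Q$ unless $G$ is abelian. One could suspect that the exponent $Q-1$ only reflects the method of proof. We show in Theorem \ref{lower} that it does not: among the metrics which are $(1+\varepsilon)$-bi-Lipschitz to a left-invariant one, the largest value of $\dim\cH_d$ is of order exactly $d^{Q-1}$. To our knowledge, no lower bound beyond the order $d^{n-1}$ was known. We also find one metric which works for all $d$ at once, with the loss of a power of $\log\log d$ that we have not been able to remove.

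Here is the plan of the paper. Section 2 collects definitions and standard facts, and Section 3 contains the statements. The upper bounds are proved in Section 4. The next three sections are devoted to the lower bound: we describe a self-similar system of thin tubes in Section 5, reduce to a one-parameter family of subelliptic operators in Section 6, and analyze this family in Section 7. The curves which carry the tubes are constructed in Appendix A, and a resolvent estimate is proved in Appendix B.

\section{Notations and preliminaries}

We write $A\lesssim B$ if $A\leq CB$ with $C$ depending only on the fixed data, and $A\approx B$ if $A\lesssim B\lesssim A$. The average of $u$ over a set $E$ is $[u]_E$. Functions are complex valued and dimensions are taken over $\C$; for a real equation this gives the same count as for real solutions.

\subsection{The mean value inequality}
Let $(X,\rho)$ be a metric space with a base point $o$, and set $|x|=\rho(o,x)$. Let $\mu$ be a Borel measure such that $V(x,r)=\mu(B(x,r))$ is positive and finite for all open balls. Let $\cH$ be a vector space of Borel maps from $X$ to $\C^q$, and put
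\[ \cH_d=\Big\{u\in\cH\,:\,\sup_{x\in X}\,(1+|x|)^{-d}|u(x)|<+\infty\Big\}. \]

\begin{definition}
We say that $\cH$ satisfies the mean value inequality if there is $C_M<+\infty$ such that for all $u\in\cH$, $x\in X$ and $r>0$,
\begin{equation}\label{MV}
|u(x)|^2\leq \frac{C_M}{V(x,r)}\int_{B(x,r)}|u|^2\,d\mu .
\end{equation}
\end{definition}

By Moser's iteration, this holds for the harmonic functions on a complete manifold with the doubling property and the scale invariant $L^2$ Poincar\'e inequality, and these two properties are stable under bi-Lipschitz changes of metric \cite{SC}. The same is true on graphs \cite{De}. Sections of a Hermitian bundle of rank $q$ fit in this setting through a Borel orthonormal frame. When $\cH$ is the space of harmonic functions of a manifold $(M,g)$ we write $\cH_d(M,g)$.

\subsection{Carnot groups}
We refer to \cite{FS} for background. A Carnot group $G$ is a simply connected Lie group whose Lie algebra is stratified as $\mathfrak g_1\oplus\dots\oplus\mathfrak g_s$. We identify $G$ with $\R^n$ by the exponential map, so that Lebesgue measure $dx$ is a bi-invariant Haar measure. The dilations $\delta_r$ multiply it by $r^Q$, where $Q=\sum_w w\dim\mathfrak g_w\geq n$ is the homogeneous dimension.

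Fix a left-invariant Riemannian metric $g_0$ and a basis $X_1,\dots,X_n$ of left-invariant fields, with $X_i\in\mathfrak g_{w_i}$ and $X_1,\dots,X_\ell$ spanning $\mathfrak g_1$. Then $|du|^2_{g_0}=\sum g^{ii'}X_iu\,\overline{X_{i'}u}$ with a constant positive definite matrix $(g^{ii'})$. We choose $X_1,\dots,X_\ell$ so that the block $(g^{ii'})_{i,i'\leq\ell}$ is the identity.

On $G$, the symbol $\nabla u=(X_1u,\dots,X_\ell u)$ is the horizontal gradient, $H^1$ and $H^1_0$ are the corresponding Sobolev spaces, $\rho$ is the Carnot--Carath\'eodory distance and $o=0$. A ball of radius $r$ has measure $cr^Q$, and $1+\rho$ is comparable to $1$ plus the distance of $g_0$. The manifold $(G,g_0)$ satisfies the Poincar\'e inequality and \eqref{doubling} with $\nu=Q$ \cite{SC}. We shall use Jerison's inequality \cite{Je}: for every ball $B$ of radius $r$,
\begin{equation}\label{Jerison}
\int_B|u-[u]_B|^2\,dx\lesssim r^2\int_B|\nabla u|^2\,dx .
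\end{equation}
It implies Rellich's lemma, that bounded subsets of $H^1_{loc}$ are relatively compact in $L^2_{loc}$.

Finally, let $h:G\to\R$ be the first coordinate. It is a $1$-Lipschitz group homomorphism, and $h\circ\delta_r=rh$. For $p,p'\in G$ we define the segment
\[ [p,p']=\{p\exp(s\log(p^{-1}p'))\,:\,0\leq s\leq1\}. \]
Segments are preserved by left translations and dilations, and along them $h$ is an affine function of $s$.

\section{Main results and comments}

We begin with the upper bound.

\begin{thm}\label{upper}
Assume that $\cH$ satisfies \eqref{MV}, that $V(o,r)=O(r^\tau)$ as $r\to+\infty$ for some $\tau\geq0$, and that $X$ has covering exponent $Q>1$ with constant $K$. Then for every $d\geq0$,
\[ \dim\cH_d\leq \frac{4^{Q+1}}{Q-1}\,q\,C_M K\,(2d+\tau+2)^{Q-1}. \]
\end{thm}

The last hypothesis has the following meaning.

\begin{definition}{Covering exponent.}\\
We say that $X$ has covering exponent $Q$ with constant $K$ if for every $\varepsilon_0>0$ there is $R_0$ such that, for $R\geq R_0$ and $\varepsilon_0\leq\varepsilon\leq1$, the ball $B(o,R)$ can be covered by at most $K\varepsilon^{-Q}$ balls of radius $\varepsilon R$.
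\end{definition}

\begin{cor}\label{cordoubling}
If \eqref{doubling} holds with $\nu>1$ and $\cH$ satisfies \eqref{MV}, then
\[ \dim\cH_d\leq C(\nu)\,q\,C_MC_D\,d^{\nu-1}\qquad\text{for all }d\geq1. \]
\end{cor}

\begin{proof}
Take a maximal $\varepsilon R$-separated subset of $B(o,R)$. For $y$ in this set, the balls $B(y,\varepsilon R/2)$ are disjoint and lie in $B(o,2R)\subset B(y,3R)$. By \eqref{doubling} there are at most $C_D(6/\varepsilon)^\nu$ of them. So Theorem \ref{upper} applies with $Q=\tau=\nu$.
\end{proof}

The exponent can often be lowered. Recall that a distance $\theta$ on $X$ is quasisymmetric to $\rho$ if there is a homeomorphism $\eta$ of $[0,+\infty)$ such that $\theta(x,y)/\theta(x,z)\leq\eta\big(\rho(x,y)/\rho(x,z)\big)$ whenever $x\neq z$.

\begin{thm}\label{conformal}
Assume that $\mu$ is doubling, that $\cH$ satisfies \eqref{MV}, and that every positive integer is the distance from $o$ to some point. If $(X,\theta)$ has covering exponent $Q>1$ for some distance $\theta$ quasisymmetric to $\rho$, then $\dim\cH_d\lesssim d^{Q-1}$ for $d\geq1$.
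\end{thm}

We add a few remarks on these statements.
\begin{enumerate}
\item The condition on distances in Theorem \ref{conformal} holds on all complete noncompact connected manifolds and all infinite connected locally finite graphs. The theorem applies to every $Q>1$ larger than the conformal Assouad dimension of $X$, that is, the infimum of the Assouad dimensions of the spaces $(X,\theta)$; see \cite{MT}.
\item For example, the Grushin plane generated by $\partial_x$ and $x^k\partial_y$ satisfies \eqref{doubling} only for $\nu\geq k+2$, but it is quasisymmetric to $\R^2$ \cite{Me}. The bound there is $O(d)$ for every $k$.
\item For $Q=1$, the proof of Theorem \ref{upper} gives $16\,qC_MK\log(4d+2\tau+4)$.
\end{enumerate}

We now come to optimality.

\begin{thm}\label{lower}
Let $G$ be a Carnot group of dimension $n\geq3$ and homogeneous dimension $Q$, let $g_0$ be a left-invariant Riemannian metric, and let $\varepsilon>0$. Let $\mathcal G_\varepsilon$ be the set of smooth metrics $g$ with $g_0\leq g\leq(1+\varepsilon)g_0$. Then, with constants depending only on $G$, $g_0$ and $\varepsilon$,
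\begin{equation}\label{extremal}
\max_{g\in\mathcal G_\varepsilon}\ \dim\cH_d(G,g)\approx d^{Q-1}\qquad\text{for all }d\geq1.
\end{equation}
Moreover, there is one metric $g\in\mathcal G_\varepsilon$ such that
\begin{equation}\label{single}
\dim\cH_d(G,g)\gtrsim\Big(\frac{d}{\log\log d}\Big)^{Q-1}\qquad\text{for all }d\geq16.
\end{equation}
In both lower bounds the metrics can be taken conformal to $g_0$.
\end{thm}

The upper bound in \eqref{extremal} follows from Corollary \ref{cordoubling}. In this special case it is also within reach of the argument of \cite{Li}, \cite{HJ}, so the content of the theorem lies in the lower bounds. If $G$ is not abelian, they show that the growth exponent of $\dim\cH_d$ is not preserved by bi-Lipschitz changes of metric, however small.

\section{Proofs of Theorem \ref{upper} and Theorem \ref{conformal}}

We use the comparison of traces and determinants of Gram matrices introduced in \cite{Li}. It leads to integrating the reciprocal of the volume of a Whitney ball over the layers near a sphere. For a given sphere these layers may be too heavy, so we average over the radius. Averaging of this kind is a familiar substitute for thin boundaries in the theory of singular integrals; see \cite{NTV}.

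\begin{proof}[Proof of Theorem \ref{upper}]
Let $E\subset\cH_d$ be a subspace of finite dimension $k\geq1$. Let $A_s$ be the Gram matrix of a fixed basis of $E$ in $L^2(B(o,s))$. By \eqref{MV}, $A_s$ is positive definite for large $s$. The function $\varphi(s)=\log\det A_s$ is nondecreasing, and by Hadamard's inequality $\varphi(s)\leq k(2d+\tau)\log s+O(1)$. Set $\varepsilon=(2d+\tau+2)^{-1}\leq1/2$. Then there are arbitrarily large $R$ for which
\[ \varphi(2R)-\varphi(R/2)\leq k\varepsilon^{-1}\log4 . \]
For such an $R$ we have
\begin{equation}\label{goodR}
\frac1R\int_R^{2R}\big(\varphi(s)-\varphi(s-\varepsilon R)\big)\,ds\leq\varepsilon\big(\varphi(2R)-\varphi(R/2)\big)\leq k\log4 .
\end{equation}

Let $R\leq s\leq2R$ and let $u_1,\dots,u_k$ be a basis of $E$ which is orthonormal in $L^2(B(o,s))$. Let $|x|<s$. By \eqref{MV} on the ball $B(x,s-|x|)\subset B(o,s)$, the evaluation of any one component at $x$ is a linear form on $E$ whose squared norm is at most $C_M/V(x,s-|x|)$. Hence $\sum_i|u_i(x)|^2\leq qC_M/V(x,s-|x|)$. The arithmetic-geometric mean inequality now gives
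\[ k\,e^{(\varphi(s-\varepsilon R)-\varphi(s))/k}\leq\tr\big(A_s^{-1}A_{s-\varepsilon R}\big)\leq qC_M\int_{|x|<s-\varepsilon R}\frac{d\mu(x)}{V(x,s-|x|)} . \]
Average in $s$. On the left we use Jensen's inequality and \eqref{goodR}. On the right we use Fubini's theorem and the variable $t=s-|x|$. We obtain
\[ \frac k4\leq\frac{qC_M}{R}\int_{\varepsilon R}^{2R}\int_{B(o,2R)}\frac{d\mu(x)}{V(x,t)}\,dt . \]
A ball $B'$ of radius $t/2$ is contained in $B(x,t)$ for each $x\in B'$, so $\int_{B'}V(x,t)^{-1}d\mu(x)\leq1$. If $R$ is large enough, the inner integral is therefore at most $K(4R/t)^Q$. Thus
\[ k\leq4^{Q+1}qC_MK\int_\varepsilon^2t^{-Q}\,dt\leq\frac{4^{Q+1}}{Q-1}\,qC_MK\,\varepsilon^{1-Q}. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{conformal}]
We check the hypotheses of Theorem \ref{upper} in $(X,\theta,\mu)$. The two distances define the same topology. Fix an integer $L\geq2$ with $\eta(1/L)\leq1/2$, and points $x_j$ with $|x_j|=L^j$ for $j\geq0$. Then $\theta(o,x_{j+1})\geq2\theta(o,x_j)$, and $\theta(o,x)\geq\theta(o,x_j)/\eta(1)$ if $|x|\geq L^j$. Hence $\theta$ is unbounded and
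\[ 1+|x|\lesssim(1+\theta(o,x))^A,\qquad A=\log_2L . \]
It follows that the elements of $\cH_d$ have growth order at most $Ad$ for $\theta$. Since $\mu$ is doubling, it also follows that $\mu(B_\theta(o,r))$ is finite and grows at most polynomially.

Consider a ball $B_\theta(x,s)$, and let $r>0$ be the $\rho$-distance from $x$ to its complement. Pick $y$ in the complement with $\rho(x,y)<2r$. If $\rho(x,z)\geq2Lr$, then $\theta(x,z)\geq2\theta(x,y)\geq s$. Thus
\[ B(x,r)\subset B_\theta(x,s)\subset B(x,2Lr). \]
By the doubling property, \eqref{MV} holds for the $\theta$-balls with another constant.
\end{proof}

\section{Preliminaries to the proof of Theorem \ref{lower}}

From now on $G$ and $g_0$ are fixed, with $Q\geq n\geq3$. Unless otherwise stated, constants depend on $G$ and $g_0$ only.

\subsection{A system of tubes}
For an integer $m\geq3$ and $j\in\Z$, set
\[ t_j=2^{j/m},\qquad r_j=t_j/m . \]
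Note that $t_j-t_{j-1}\geq r_j/2$. The next proposition provides about as many separated curves from the origin to infinity as the volume permits.

\begin{prop}\label{curves}
There are constants $0<c_0\leq1\leq C_1$ with the following property. For each $m\geq3$ there exist an integer $k\geq m^{Q-1}$, a permutation $\pi$ of $\{1,\dots,k\}$ and points $p_{i,j}\in G$, $1\leq i\leq k$, $j\in\Z$, such that
\begin{enumerate}
\item $h(p_{i,j})=t_j$ and $\delta_2p_{i,j}=p_{\pi(i),j+m}$;
\item $|p_{i,j}|\leq C_1t_j$ and $\rho(p_{i,j},p_{i,j+1})\leq C_1r_j$;
\item if $x\in[p_{i,j},p_{i,j+1}]$, $y\in[p_{i',j'},p_{i',j'+1}]$ and $i\neq i'$, then $\rho(x,y)\geq c_0h(x)/m$.
\end{enumerate}
\end{prop}

We prove it in Appendix A. Let us thicken these curves. Divide the parameter interval of $[p_{i,j},p_{i,j+1}]$ into $L$ equal parts. By (2) and scaling, we can fix a constant $L$ such that consecutive division points are at distance at most $c_0r_j/10$. Let $U_{i,j}$ be the union of the $L+1$ balls of radius $c_0r_j/5$ centered at the division points, and let $B_{i,j}$ be the one centered at $p_{i,j}$. Put
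\[ U_i=\bigcup_{j\in\Z}U_{i,j},\qquad U=U^{(m)}=\bigcup_{i=1}^kU_i,\qquad U_i^{j,j'}=\bigcup_{j\leq l\leq j'}U_{i,l}. \]
Then $\delta_2U=U$. By (3), the doubles of two balls belonging to different tubes $U_i$ are disjoint. Also,
\begin{equation}\label{heights}
t_{j-1}<h<t_{j+2}\quad\text{on the doubles of the balls of }U_{i,j}.
\end{equation}

By (2) there is a constant $C_2\geq1$ such that $|x|\leq C_2h(x)$ on $U$. Define
\[ N(x)=\max\big(|h(x)|,|x|/C_2\big),\qquad\Omega_s=\{N<s\},\qquad\Omega=\Omega_1 . \]
The function $N$ is $1$-Lipschitz and homogeneous of degree one, and $N=h$ on $U$. The set $\Omega$ is open, bounded, connected and independent of $m$.

\begin{lem}\label{tubes}
Write $u_{i,j}=[u]_{B_{i,j}}$. For $-2m\leq j<j'\leq m$ and $u\in H^1(U_i^{j,j'})$,
\begin{align}
|u_{i,j}-u_{i,j'}|^2&\lesssim(j'-j)\,m^{Q-2}\int_{U_i^{j,j'}}|\nabla u|^2,\label{P1}\\
\int_{U_i^{j,j'}}|u-u_{i,j}|^2&\lesssim\Big(\frac{j'-j}{m}\Big)^2\int_{U_i^{j,j'}}|\nabla u|^2.\label{P2}
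\end{align}
Furthermore, there are functions $\psi_1,\dots,\psi_k\in H^1(\Omega)$ such that $\psi_i=1$ on $U_i\cap\Omega$, $\psi_i\psi_{i'}=0$ for $i\neq i'$, and
\begin{equation}\label{psi}
\int_\Omega|\psi_i|^2\lesssim m^{1-Q},\qquad\int_\Omega|\nabla\psi_i|^2\lesssim m^{3-Q}.
\end{equation}
\end{lem}

\begin{proof}
Two consecutive balls of a tube share a fixed proportion of their measure, and $r_l\approx1/m$ for $-2m\leq l\leq m$. So \eqref{Jerison} gives, for these $l$,
\[ \int_{U_{i,l}}|u-u_{i,l}|^2\lesssim m^{-2}\int_{U_{i,l}}|\nabla u|^2,\qquad|u_{i,l+1}-u_{i,l}|^2\lesssim m^{Q-2}\int_{U_i^{l,l+1}}|\nabla u|^2 . \]
The sets $U_{i,l}$ have bounded overlap by \eqref{heights}. The second inequality and the Cauchy--Schwarz inequality give \eqref{P1}. Then \eqref{P2} follows from the first inequality and \eqref{P1}, since each $U_{i,l}$ has measure $\lesssim m^{-Q}$.

Let $\psi_i(x)$ be the supremum of $\min\big(1,(2-\rho(x,y)/r)_+\big)$ over the balls $B(y,r)$ of $U_i$. By \eqref{heights}, only the indices $j\leq0$ contribute in $\Omega$. The two integrals in \eqref{psi} are thus controlled by $\sum_{j\leq0}r_j^Q\lesssim m^{1-Q}$ and by $\sum_{j\leq0}r_j^{Q-2}\lesssim m^{3-Q}$, where we use $Q\geq3$. The same bounds for finite suprema show that $\psi_i\in H^1(\Omega)$.
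\end{proof}

\subsection{Self-similar solutions}
By a \emph{coefficient} we mean a real measurable function $a$ on $G$, bounded above and below by positive constants, with $a\circ\delta_2=a$. An $a$-solution in an open set is a function $u\in H^1_{loc}$ such that $\int a\nabla u\cdot\nabla\phi=0$ for all test functions $\phi$. The operator
\[ Du=(u\circ\delta_{1/2})|_\Omega \]
acts on the space of $a$-solutions in $\Omega$.

\begin{definition}
We denote by $\cN(a,d)$ the sum of the dimensions of the generalized eigenspaces of $D$ in this space, over the eigenvalues $\lambda$ with $|\lambda|>2^{-d}$.
\end{definition}

A generalized eigenvector $u$ with nonzero eigenvalue lies in the range of $D$. Hence it is the restriction of an $a$-solution in $\Omega_2$, and in particular $u\in H^1(\Omega)$. So $\cN(a,d)$ can be computed equally well among the solutions with $u\in L^2(\Omega)$, or among those with $\nabla u\in L^2(\Omega)$. On the former space $D$ is compact, by Caccioppoli's inequality and Rellich's lemma. Thus $\cN(a,d)$ is finite.

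\subsection{Sketch of the proof of Theorem \ref{lower}}
It is enough to find coefficients close to $1$ for which $\cN(a,d)$ is large. We multiply the coefficient by a number $z$ on $U$. When $z$ is a large multiple of $m^2$, each tube behaves like an insulated wire and carries its own almost constant potential, so that $D$ has $k$ eigenvalues of modulus at least $1/2$. The logarithm of the modulus of the product of the $k$ largest eigenvalues is subharmonic and bounded above as a function of $\sqrt z$ in the right half-plane. Passing from $\sqrt z\approx m$ to $\sqrt z\approx1$ costs a factor $m$. This leaves about $m^{Q-1}$ solutions of growth order about $m$.

\section{Reductions}

\subsection{First reduction}
We pass from a coefficient to a smooth Riemannian metric. Constructions of entire solutions from those of a limit at infinity go back to \cite{Lin} and \cite{Di}.

\begin{lem}\label{transfer}
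Let $a$ be a coefficient with $1\leq a\leq1+\varepsilon$. There is a smooth metric $g$ conformal to $g_0$, with $g_0\leq g\leq(1+\varepsilon)^2g_0$, such that $\dim\cH_{d+1}(G,g)\geq\cN(a,d)$ for all $d>0$.
\end{lem}

\begin{proof}
Let $\tilde a(x)=\int a(y)\chi(y^{-1}x)\,dy$, where $\chi\geq0$ is a test function of integral one, and let $g=\tilde a^{2/(n-2)}g_0$. The Dirichlet integral of $g$ is a constant multiple of $\int\tilde a\,|du|^2_{g_0}dx$. Let $\cS_j$ be the space of those $u\in L^2(\Omega)$ for which $u\circ\delta_{2^{-j}}$ is $g$-harmonic in $\Omega_{2^j}$. Equivalently, for all test functions $\phi$,
\begin{equation}\label{rescaled}
\int_\Omega a_j\sum_{i,i'}g^{ii'}\,X^{(j)}_iu\,X^{(j)}_{i'}\phi=0,\qquad a_j=\tilde a\circ\delta_{2^j},\quad X_i^{(j)}=2^{-j(w_i-1)}X_i .
\end{equation}
We have $D\cS_j\subset\cS_{j-1}$. Since $a\circ\delta_2=a$, Lebesgue's differentiation theorem shows that $a_j\to a$ almost everywhere. Let $\cS$ be the closed subspace of $L^2(\Omega)$ formed by the $a$-solutions. We need two facts.

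(i) \emph{If $u_j\in\cS_j$ is bounded in $L^2(\Omega)$ along a sequence $j\to+\infty$, then a subsequence converges to an element of $\cS$, weakly in $L^2(\Omega)$ and strongly in $L^2_{loc}(\Omega)$.} Indeed, by Caccioppoli's inequality all the $X_i^{(j)}u_j$ are bounded in $L^2_{loc}$, and Rellich's lemma gives a limit $u$. For $w_i>1$, the functions $X_i^{(j)}u_j$ tend to zero as distributions, hence weakly in $L^2_{loc}$. We can therefore pass to the limit in \eqref{rescaled}.

(ii) \emph{If $u$ is an $a$-solution in $\Omega_2$, then its distance to $\cS_j$ in $L^2(\Omega)$ tends to zero.} To see this, take $f\in C^\infty(G)$ close to $u$ in $H^1(\Omega)$, and solve \eqref{rescaled} with boundary values $f$. The solutions $u_j$ have bounded energy, so $u_j-f$ is bounded in $H^1_0(\Omega)$. Arguing as in (i), and applying Rellich's lemma to $u_j-f$ extended by zero, we find that $u_j$ converges in $L^2(\Omega)$ to the $a$-solution $u'\in f+H^1_0(\Omega)$. Finally $\|u'-u\|_{L^2(\Omega)}\leq C\|f-u\|_{H^1(\Omega)}$.

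Fix $\alpha\in(2^{-d-1},2^{-d})$ which is not the modulus of an eigenvalue of $D$ on $\cS$. Split $\cS=E\oplus F$ according to the parts of the spectrum outside and inside the circle of radius $\alpha$. Then $\cN(a,d)\leq\dim E<+\infty$. Let $\|\cdot\|$ be the norm of $L^2(\Omega)$. For some integer $p\geq1$,
\[ \|D^pu\|\geq2\alpha^p\|u\|\quad\text{on }E,\qquad\|D^pu\|\leq\alpha^p\|u\|\quad\text{on }F. \]
Let $\Pi$ be a bounded projection of $L^2(\Omega)$ onto $E$ which vanishes on $F$, and let $\cC=\{u:\|u-\Pi u\|\leq\|\Pi u\|\}$. We claim that there is $j_0$ such that, for $j\geq j_0$,
\begin{equation}\label{cone}
u\in\cS_j\cap\cC\quad\Longrightarrow\quad D^pu\in\cC\ \text{ and }\ \|\Pi D^pu\|\geq\alpha^p\|\Pi u\| .
\end{equation}
If not, take counterexamples $u_j$ with $\|\Pi u_j\|=1$ and $j\to+\infty$. The limit $u\in\cS$ given by (i) satisfies $\|\Pi u\|=1$ and $\|u-\Pi u\|\leq1$. Hence $\|\Pi D^pu\|\geq2\alpha^p$ and $\|D^pu-\Pi D^pu\|\leq\alpha^p$. As $D^pu_j\to D^pu$ in $L^2(\Omega)$, this is a contradiction.

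Apply (ii) to a basis of $E$. For large $L$ we get a subspace of $\cS_{j_0+Lp}$ of dimension $\dim E$ contained in $\cC$. After dilation it becomes a space $E_L$ of $g$-harmonic functions in $\Omega_{2^{j_0+Lp}}$. Put $\Psi f=\Pi(f\circ\delta_{2^{j_0}})$. Iterating \eqref{cone}, we obtain
\begin{equation}\label{growth}
\|f\circ\delta_{2^{j_0+lp}}\|\leq2\alpha^{-lp}\|\Psi f\|,\qquad f\in E_L,\quad0\leq l\leq L .
\end{equation}
So $\Psi:E_L\to E$ is injective, hence onto. Given $u\in E$, choose $f_L\in E_L$ with $\Psi f_L=u$. By \eqref{growth}, a subsequence converges locally uniformly to a harmonic function $f$ on $G$, which satisfies $\Psi f=u$ and \eqref{growth} for all $l$. Since $\alpha^{-1}<2^{d+1}$, the mean value inequality gives $f\in\cH_{d+1}(G,g)$. Thus $\Psi$ maps $\cH_{d+1}(G,g)$ onto $E$.
\end{proof}

\subsection{Second reduction}
Given $m$ and a coefficient $b$ with $1\leq b\leq2$, set
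\begin{equation}\label{az}
a_z=zb\quad\text{on }U^{(m)},\qquad a_z=b\quad\text{elsewhere}.
\end{equation}
Everything will follow from the next statement, which is proved in Section 7.

\begin{prop}\label{key}
There are constants $m_0$, $C$ and $c>0$ such that for all $m\geq m_0$, all such $b$ and all $A>0$, the set of $z\in[1,2]$ for which
\[ \cN(a_z,3Am)<\tfrac12m^{Q-1} \]
has Lebesgue measure at most $Ce^{-cA}$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{lower}, assuming Proposition \ref{key}]
By Lemma \ref{transfer}, it suffices to prove the two lower bounds for $\cN(a,d)$, with $1\leq a\leq1+\varepsilon$ and $0<\varepsilon\leq1$ arbitrary. As constants are harmonic, we may assume that $d$ is large.

For \eqref{extremal}, take $b=1$, choose $A$ with $Ce^{-cA}<\varepsilon$, and let $m=\lfloor d/(3A)\rfloor$. There is $z\in[1,1+\varepsilon]$ with $\cN(a_z,d)\geq\frac12m^{Q-1}$.

For \eqref{single}, consider the integers $l\geq2$ with $2^l\geq m_0$, and set $\varepsilon_l=\varepsilon/(4l^2)$. Let the $z_l$ be independent random variables, uniformly distributed in $[1,1+\varepsilon_l]$. Define
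\[ a(x)=\prod_{l\,:\,x\in U^{(2^l)}}z_l . \]
This is a coefficient, and $1\leq a\leq e^{\varepsilon/2}\leq1+\varepsilon$. Let $A_l=C'\log l$, and consider the event
\[ \cN(a,3A_l2^l)<\tfrac12\,2^{l(Q-1)} . \]
It is closed in the product topology, because $\cN(\cdot,d)$ is lower semicontinuous under uniform convergence (see Section 7.1). When all the variables but $z_l$ are fixed, $a$ has the form \eqref{az} with $m=2^l$ and $z=z_l$. So the event has probability at most $Ce^{-cA_l}/\varepsilon_l$, which is less than $1/(4l^2)$ if $C'=C'(\varepsilon)$ is large. Hence for some choice of the $z_l$ none of these events occurs. For large $d$, the largest $l$ with $3A_l2^l\leq d$ satisfies $2^l\gtrsim d/\log\log d$, and \eqref{single} follows.
\end{proof}

\section{Continuation in the contrast and end of the proof}

We now prove Proposition \ref{key}. We fix $m$ and $b$; no implicit constant below depends on them.

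\subsection{A holomorphic family of compact operators}
Let $Y$ be the space of $u\in H^1_{loc}(\Omega)$ with $\nabla u\in L^2(\Omega)$. Define
\[ P:Y\to\C^k,\qquad Pu=(u_{i,-m})_{1\leq i\leq k}. \]
Thus $Pu$ lists the values of $u$ on the tubes at height $1/2$. By \eqref{Jerison} and the connectedness of $\Omega$, the norm $(|Pu|^2+\|\nabla u\|_2^2)^{1/2}$ makes $Y$ a Hilbert space which embeds continuously in $H^1_{loc}(\Omega)$.

Define $a_z$ by \eqref{az} for all $z\in\C\setminus(-\infty,0]$. The real part of $z^{-1/2}a_z$ is bounded below by a positive number depending on $z$. By the Lax--Milgram lemma, for each $u\in Y$ there is a unique $S_zu\in u+H^1_0(\Omega)$ which solves the equation with coefficient $a_z$. We set
\[ T_z=DS_z:Y\to Y. \]
This operator depends holomorphically on $z$. It is compact by Caccioppoli's inequality and Rellich's lemma. Let $\lambda_1(z),\lambda_2(z),\dots$ be its nonzero eigenvalues, repeated according to algebraic multiplicity, ordered by nonincreasing modulus, and followed by zeros if there are finitely many.

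The range of $T_z$ consists of solutions, and $T_z=D$ on solutions. Hence, for $z>0$,
\begin{equation}\label{count}
\cN(a_z,d)=\#\{i\,:\,|\lambda_i(z)|>2^{-d}\}.
\end{equation}
The same description holds for any coefficient $a$, with an operator which is norm continuous in $a\in L^\infty$. This gives the lower semicontinuity used in Section 6.2. Finally, a change of variables gives $\int_\Omega|\nabla Du|^2=2^{Q-2}\int_{\Omega_{1/2}}|\nabla u|^2$, and constants have eigenvalue $1$. So for all $z$ in the slit plane,
\begin{equation}\label{radius}
|\lambda_i(z)|\leq\Lambda:=2^{(Q-2)/2}.
\end{equation}

\subsection{Analysis at high contrast}

\begin{prop}\label{contrast}
There are constants $M\geq1$ and $m_0$ such that $|\lambda_k(Mm^2)|\geq1/2$ for $m\geq m_0$.
\end{prop}

\begin{proof}
Let $M\geq1$, to be chosen last. Implicit constants in this proof do not depend on $M$. Write $a,S,T$ for $a_z,S_z,T_z$ at $z=Mm^2$, and give $Y$ the equivalent Hilbert norm
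\[ \|u\|^2=|Pu|^2+e(u),\qquad e(u)=m^{Q-3}\int_\Omega a|\nabla u|^2 . \]

\medskip
\noindent\textbf{Step 1: $T$ almost permutes the values on the tubes.}
Since $a\geq Mm^2$ on $U$, summing \eqref{P1} over $i$ gives
\begin{equation}\label{drop}
\sum_i|u_{i,j}-u_{i,j'}|^2\lesssim M^{-1}e(u),\qquad u\in Y,\quad-2m\leq j<j'\leq-2 .
\end{equation}
If $u\in H^1_0(\Omega)$ is extended by zero, we may also take $j'=1$, and $u_{i,1}=0$ by \eqref{heights}. As $e(Su)+e(u-Su)=e(u)$, it follows that
\begin{equation}\label{PS}
|PSu-Pu|^2\lesssim M^{-1}e(u),\qquad u\in Y .
\end{equation}
The $i$-th entry of $PTu$ is $(Su)_{\pi^{-1}(i),-2m}$. Let $\Theta$ be the unitary operator on $\C^k$ given by $(\Theta c)_i=c_{\pi^{-1}(i)}$. By \eqref{drop} and \eqref{PS},
\begin{equation}\label{permute}
|PTu-\Theta Pu|^2\lesssim M^{-1}e(u).
\end{equation}
Since $e(Tu)\leq2^{Q-2}e(u)$, we also get $\|T\|\lesssim1$.

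For $c\in\C^k$ put $Jc=\sum_ic_i\psi_i$. Then $PJ=I$. The gradient of $Jc$ vanishes on $U$, and $a\leq2$ elsewhere. So \eqref{psi} yields
\begin{equation}\label{J}
e(Jc)\lesssim|c|^2,\qquad\int_\Omega|Jc|^2\lesssim m^{1-Q}|c|^2 .
\end{equation}
In particular $I-JP$ is a projection onto $\ker P$ of norm $\lesssim1$.

\medskip
\noindent\textbf{Step 2: $T$ is small on most of $\ker P$.}
Let $0<w<1/100$ and $m\geq8/w$. We show that there is a closed subspace $Z\subset\ker P$, whose codimension in $\ker P$ is at most a number $k_0(w)$ independent of $m$ and $M$, such that
\begin{equation}\label{small}
\|Tu\|^2\lesssim(w+M^{-1})\|u\|^2,\qquad u\in Z .
\end{equation}

Cover $\Omega_{7/8}$ by $k_0(w)$ balls of radius $w^2$, contained in $\Omega$ and with bounded overlap. Let $Z$ be the set of $u\in\ker P$ such that $Su$ has mean zero on each of them. Let $u\in Z$ and $v=Su$. By \eqref{Jerison},
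\begin{equation}\label{vL2}
\int_{\Omega_{7/8}}|v|^2\lesssim w^4\int_\Omega|\nabla v|^2 .
\end{equation}
Let $l=\lfloor wm\rfloor\geq8$. The interval $[-m,-m/2]$ contains $\gtrsim1/w$ integer intervals $[j,j+l]$ with disjoint interiors. By \eqref{heights}, one of them satisfies
\begin{equation}\label{block}
\sum_i\int_{U_i^{j,j+l}}a|\nabla v|^2\lesssim w\int_\Omega a|\nabla v|^2 .
\end{equation}
Set $c=(v_{i,j})_i$. Since $Pu=0$, \eqref{PS} and \eqref{drop} give $|c|^2\lesssim M^{-1}e(u)$.

Let $\zeta$ be the function which equals $1$ where $N\leq t_{j+2}$, equals $0$ where $N\geq t_{j+l-2}$, and is affine in $N$ in between. Then $\zeta=1$ on $\Omega_{1/2}$, the support of $\zeta$ lies in $\Omega_{7/8}$, and $|\nabla\zeta|\lesssim1/w$. By \eqref{heights}, $\nabla\zeta$ vanishes on $U_i\setminus U_i^{j,j+l}$. Testing the equation for $v$ with $\zeta^2\,\overline{(v-Jc)}$, we get
\[ \int_{\Omega_{1/2}}a|\nabla v|^2\lesssim\int_\Omega a|\nabla Jc|^2+\int_\Omega a|\nabla\zeta|^2|v-Jc|^2 . \]
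We split the last integral in two. By \eqref{vL2} and \eqref{J}, the part outside $U$ is
\[ \lesssim w^2\int_\Omega|\nabla v|^2+w^{-2}m^{1-Q}|c|^2\leq w^2\int_\Omega a|\nabla v|^2+m^{3-Q}|c|^2 . \]
On $U_i$ we have $Jc=v_{i,j}$ and $a\approx Mm^2$. So by \eqref{P2} and \eqref{block}, the part inside $U$ is
\[ \lesssim w^{-2}\,w^2\sum_i\int_{U_i^{j,j+l}}a|\nabla v|^2\lesssim w\int_\Omega a|\nabla v|^2 . \]
Multiplying by $m^{Q-3}$, we obtain $e(Tu)\lesssim|c|^2+w\,e(v)\lesssim(M^{-1}+w)e(u)$. Together with \eqref{permute}, this proves \eqref{small}.

\medskip
\noindent\textbf{Step 3: counting eigenvalues.}
Consider the compact operator
\[ T^\flat=J\Theta P+(I-JP)T . \]
We have $PT^\flat=\Theta P$, and $\|T-T^\flat\|\lesssim M^{-1/2}$ by \eqref{permute}. In the decomposition $Y=J(\C^k)\oplus\ker P$, the operator $T^\flat$ is block triangular. Its diagonal blocks are $\Theta$ and the restriction $T'$ of $(I-JP)T$ to $\ker P$.

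Fix $w$ small enough, and set $m_0=\lceil8/w\rceil$. By \eqref{small}, for all large $M$ the norm of $T'$ on $Z$ is at most $1/4$. Lemma \ref{resolvent} then provides $r\in[1/2,3/4]$ such that $\|(\lambda-T')^{-1}\|\lesssim1$ for $|\lambda|=r$. On this circle $\|(\lambda-\Theta)^{-1}\|\leq4$, and therefore $\|(\lambda-T^\flat)^{-1}\|\lesssim1$.

This bound does not depend on $M$. We can thus fix a constant $M$ so large that the circle lies in the resolvent set of $T^\flat+s(T-T^\flat)$ for all $0\leq s\leq1$. The Riesz projections for the part of the spectrum outside the circle depend continuously on $s$, so they all have the same rank. The spectrum of $\Theta$ lies outside the circle, so the projection $\Pi^\flat$ at $s=0$ satisfies $P\Pi^\flat=P$ and has rank at least $k$. Hence $T$ has at least $k$ eigenvalues of modulus larger than $r\geq1/2$.
\end{proof}

\subsection{Return to low contrast}
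Analyticity in the contrast is a classical tool in the theory of composite media \cite{GP}, and the use of subharmonicity to bound growth exponents is due to M.~Herman \cite{He}. We rely on Vesentini's theorem \cite{Ve}: the logarithm of the spectral radius of a holomorphic family of bounded operators is subharmonic.

\begin{proof}[Proof of Proposition \ref{key}]
The spectral radius of the $k$-th exterior power of $T_z$ is $|\lambda_1(z)\cdots\lambda_k(z)|$. By Vesentini's theorem and \eqref{radius}, the function
\[ W(\xi)=\frac1k\sum_{i=1}^k\log\frac{\Lambda}{|\lambda_i(\xi^2)|} \]
is superharmonic and nonnegative in the half-plane $\operatorname{Re}\xi>0$. At the point $\xi_0=\sqrt M\,m>2$, Proposition \ref{contrast} gives $W(\xi_0)\leq\log(2\Lambda)$.

Let $F$ be a compact subset of $\{\xi\in[1,2]:W(\xi)>Am\}$ with measure $|F|>0$. Consider the Green potential
\[ \Gamma(\xi)=\frac1{|F|}\int_F\log\Big|\frac{\xi+x}{\xi-x}\Big|\,dx . \]
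It is harmonic in the half-plane outside $F$, and it tends to zero on the imaginary axis and at infinity. The integrand is at most $\log(1+4/|\xi-x|)$, so $\Gamma\leq\log(C/|F|)$ with an absolute constant $C>1$. Also $\Gamma(\xi_0)\geq2/\xi_0$. By the minimum principle, $W\geq Am\,\Gamma/\log(C/|F|)$. Evaluating at $\xi_0$, we find
\[ \frac{2A}{\sqrt M}\leq\log(2\Lambda)\,\log\frac{C}{|F|} . \]
Hence $|F|\leq Ce^{-cA}$. It follows that $W(\sqrt z)\leq Am$ for all $z\in[1,2]$ outside a set of measure at most $4Ce^{-cA}$.

For such a $z$, let $i=\lceil k/2\rceil$. The terms in the definition of $W$ are nonnegative and nondecreasing, so $\log(\Lambda/|\lambda_i(z)|)\leq2Am$. Thus $|\lambda_i(z)|\geq e^{-2Am}>2^{-3Am}$. By \eqref{count}, $\cN(a_z,3Am)\geq k/2\geq\frac12m^{Q-1}$.
\end{proof}

Together with the two appendices, this establishes Theorem \ref{lower}.

\appendix

\section{Construction of the curves}

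We prove Proposition \ref{curves} in three steps. Let $\Sigma_t=\{h=t\}$, equipped with its $(n-1)$-dimensional Lebesgue measure. Left and right translations map these hyperplanes to one another and preserve their measures. By scaling, a ball of radius $r$ meets $\Sigma_t$ in a set of measure $\lesssim r^{Q-1}$.

\medskip
\noindent\textbf{Step 1: a random curve.}
For some $L$, the polynomial map $\Phi(v_1,\dots,v_L)=\exp v_1\cdots\exp v_L$ sends $\mathfrak g_1^L$ onto $G$ \cite[Lemma 1.40]{FS}. By Sard's theorem it is a submersion at some point, hence on a dense open set. In particular it is a submersion at a point $v^*$ with $h(\exp v_i^*)>0$ for all $i$. By homogeneity we may assume $h(\Phi(v^*))=1$. As $h\circ\Phi$ is linear, $\Phi$ restricts near $v^*$ to a submersion from the hyperplane $\{h\circ\Phi=1\}$ to $\Sigma_1$.

Let $v$ be uniformly distributed in a small ball around $v^*$ in this hyperplane. Then $\Phi(v)$ has a bounded density on $\Sigma_1$. Parametrize the broken horizontal line from $0$ to $\Phi(v)$ as $\beta:[0,1]\to G$, in such a way that $h(\beta(s))=s$. Its Lipschitz constant is bounded independently of $v$.

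Take independent copies $\beta_l$ of $\beta$ for $l\in\Z$. Let $\gamma:[0,+\infty)\to G$ be the horizontal curve which starts at $0$ and satisfies
\[ \gamma(2^l(1+s))=\gamma(2^l)\cdot\delta_{2^l}\beta_l(s),\qquad0\leq s\leq1 . \]
It is obtained by integrating a bounded horizontal velocity, so it is uniformly Lipschitz. We have $h(\gamma(t))=t$, and $t\mapsto\delta_{1/2}\gamma(2t)$ has the same law as $\gamma$. For $t=2^l(1+s)$, the point $\gamma(t)$ is the product of the three independent factors $\gamma(2^{l-1})$, $\delta_{2^{l-1}}\beta_{l-1}(1)$ and $\delta_{2^l}\beta_l(s)$. The middle one has density $\lesssim t^{1-Q}$. Hence, for every ball,
\begin{equation}\label{density}
\mathbb P\big(\gamma(t)\in B(x,r)\big)\lesssim(r/t)^{Q-1}.
\end{equation}

\medskip
\noindent\textbf{Step 2: chains with bounded overlap.}
Choose a maximal $r_j$-separated set $Z_j\subset\Sigma_{t_j}$ and a Borel map $\kappa_j:\Sigma_{t_j}\to Z_j$ which moves points by less than $r_j$. We do this for $0\leq j<m$, and extend to all $j$ by means of $\delta_2$. For $x\in Z_j$ and $y\in Z_{j+1}$ set
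\[ f(x,y)=m^{Q-1}\,\mathbb P\big(\kappa_j(\gamma(t_j))=x,\ \kappa_{j+1}(\gamma(t_{j+1}))=y\big). \]
Draw an edge from $x$ to $y$ when $f(x,y)>0$, and discard isolated vertices. For such an edge, $|x|\lesssim t_j$ and $\rho(x,y)\lesssim r_j$. So the graph has bounded degree, and its quotient by $\delta_2$ is finite. The function $f$ is $\delta_2$-invariant, and it is a circulation: inflow equals outflow at each vertex. Its total flow from $Z_0$ to $Z_1$ is $m^{Q-1}$, and $f\lesssim1$ by \eqref{density}.

On the finite quotient graph, the circulations $F$ with $0\leq F\leq\lceil f\rceil$ form a polytope. Its vertices are integer valued, because the incidence matrix of a directed graph is totally unimodular \cite[Chapter 19]{Sch}. Maximizing the total flow from $Z_0$ to $Z_1$, we obtain an integer circulation $F\lesssim1$ with total flow $k\geq m^{Q-1}$.

Still in the quotient, replace each edge by $F$ copies and each vertex by as many copies as its inflow. Attach them so that each copy of a vertex has one incoming and one outgoing edge. The lift of this graph consists of $k$ two-sided infinite chains $(p_{i,j})_{j\in\Z}$, which $\delta_2$ permutes. They satisfy (1) and (2). Moreover, for every $x\in G$ and $j\in\Z$,
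\begin{equation}\label{overlap}
\#\{i\,:\,p_{i,j}\in B(x,r_j)\}\lesssim1 .
\end{equation}

\medskip
\noindent\textbf{Step 3: separation.}
We use a random perturbation, as is done for thick embeddings of graphs \cite{GG}. Let $\omega_{i,j}$, for $1\leq i\leq k$ and $0\leq j<m$, be independent and uniformly distributed in $\Sigma_0\cap B(0,1)$. Extend them by $\omega_{\pi(i),j+m}=\omega_{i,j}$, and set
\[ p'_{i,j}=p_{i,j}\cdot\delta_{r_j}\omega_{i,j},\qquad I_{i,j}=[p'_{i,j},p'_{i,j+1}] . \]
The new points satisfy (1) and (2) with a larger $C_1$, and $I_{i,j}$ lies within distance $Cr_j$ of $p_{i,j}$.

Let $i\neq i'$. If $|j-j'|\geq2$, then $|h(x)-h(y)|\gtrsim h(x)/m$ for $x\in I_{i,j}$ and $y\in I_{i',j'}$, which gives (3). If $|j-j'|\leq1$ and $\rho(p_{i,j},p_{i',j'})\geq C'r_j$ with a large constant $C'$, then (3) also holds whatever the $\omega$ are. For each remaining pair, and for a small $c>0$, consider the bad event
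\[ \rho(I_{i,j},I_{i',j'})\leq cr_j . \]
Up to periodicity there are finitely many bad events. Each depends on four of the variables $\omega$, which are distinct because $m\geq3$. By \eqref{overlap}, each variable occurs in a bounded number of them. The Lov\'asz local lemma \cite[Chapter 5]{AS} says that if each event shares variables with at most $\Delta$ others and has probability at most $1/(e(\Delta+1))$, then with positive probability none occurs. So it remains to show that the probability of a bad event tends to zero with $c$, uniformly.

Translate $p_{i,j}$ to the origin and dilate by $1/r_j$. The configuration is then described by the four unperturbed endpoints and the four radii of perturbation. These parameters lie in a fixed compact set, on which the radii and the increments of $h$ along both segments are bounded below.

For any value of the parameters, the two segments $I$ and $I'$ are almost surely disjoint. Indeed, condition on $I'$ and on the first endpoint $p$ of $I$. Almost surely $p\notin I'$, since $I'$ meets each hyperplane $\Sigma_t$ at most once. If $I$ passes through a point $y\in I'$, then the value $s\in(0,1]$ of its parameter there is determined by $h(y)$, and the second endpoint of $I$ is $p\exp(s^{-1}\log(p^{-1}y))$. As $y$ varies, these points lie on a smooth parametrized curve. This curve has measure zero in a hyperplane of dimension $n-1\geq2$.

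The probability of the bad event is thus an upper semicontinuous function of the parameters which decreases to zero with $c$. By Dini's theorem the convergence is uniform. This gives (3) for a suitable constant $c_0$. \qed

\section{A resolvent estimate}

\begin{lem}\label{resolvent}
Let $T$ be an operator of norm at most $C_0$ on a Hilbert space. Suppose that $\|Tu\|\leq\|u\|/4$ on a closed subspace of codimension at most $k_0$. Then there is $r\in[1/2,3/4]$ such that $\|(\lambda-T)^{-1}\|\leq C(C_0,k_0)$ for all $|\lambda|=r$.
\end{lem}

\begin{proof}
Composing $T$ with the orthogonal projections onto the subspace and onto its complement, write $T=T_1+T_2$. Here $\|T_1\|\leq1/4$, $\|T_2\|\leq C_0$, and $T_2$ has rank at most $k_0$. For $|\lambda|>1/3$,
\[ \lambda-T=(\lambda-T_1)(I-F(\lambda)),\qquad F(\lambda)=(\lambda-T_1)^{-1}T_2,\qquad\|F(\lambda)\|\leq12C_0 . \]
The function $\Delta(\lambda)=\det(I-F(\lambda))$ is holomorphic on $\{|\lambda|>1/3\}\cup\{\infty\}$. It is bounded by $(1+12C_0)^{k_0}$ and equals $1$ at infinity.

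By Montel's theorem, the holomorphic functions with these two properties form a compact family. Each of them has no zero on some circle $|\lambda|=r$ with $r\in[1/2,3/4]$. By compactness there is $c=c(C_0,k_0)>0$ such that each of them has modulus at least $c$ on one such circle.

Take such a circle for $\Delta$. The span of the ranges of $F(\lambda)$ and $F(\lambda)^*$ has dimension at most $2k_0$ and is invariant under $F(\lambda)$, which vanishes on its orthogonal complement. Cramer's rule on this span bounds $(I-F(\lambda))^{-1}$ in terms of $C_0$, $k_0$ and $c$.
\end{proof}

\end{document}
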